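\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amsfonts}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{definition}{Definition}

\def\P{{\bf P}}
\def\E{{\bf E}}
\def\F{{\cal F}}
\def\Cay{{\rm Cay}}

\title{Disconnected free minimal spanning forests and non-uniqueness at $p_u$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finitely generated nonamenable group has a Cayley graph on which the Free Minimal Spanning Forest (FMSF) has infinitely many trees. For a nonabelian free group, every high enough power of the standard tree is such a graph. This gives a negative answer to the question of Lyons and Peres whether the FMSF is connected on graphs roughly isometric to a tree. We also show that if the group is one-ended and finitely presented, then Bernoulli percolation on the same graph has infinitely many infinite clusters at the uniqueness threshold $p_u$. Hence, for surface groups, the number of infinite clusters at $p_u$ depends on the generating set. Both results come from a jump of the connection probabilities, which causes many edges to be insertable into the FMSF without the deletion of any other edge.
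\end{abstract}

\section{Introduction}\label{s.intro}

We show that two basic properties of a Cayley graph can be destroyed by a change of generators: connectedness of the Free Minimal Spanning Forest (FMSF, see Definition \ref{msf}), and uniqueness of the infinite cluster at $p_u$. Throughout, percolation means Bernoulli bond percolation, and $\tau_p(x,y)$ is the probability that $x$ and $y$ are in the same cluster at parameter $p$. The thresholds for the existence and for the uniqueness of an infinite cluster are $p_c$ and $p_u$. Cayley graphs are taken with respect to finite symmetric generating sets, and have no loops or multiple edges. The $r$'th {\it power} of a graph joins all pairs of distinct vertices at distance at most $r$. For background we refer to \cite{LP}.

Our main results are the next two theorems.

\begin{theorem}\label{main1}
Let $\Gamma$ be a finitely generated nonamenable group and let $\epsilon>0$. Then $\Gamma$ has a Cayley graph $G$ with the following properties.
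\begin{enumerate}
\item The FMSF of $G$ has infinitely many trees almost surely.
\item There are an edge $\{x,y\}$ of $G$ and a number $p_*\in(p_c,1)$ such that $\tau_{p_*}(x,y)\leq\epsilon$, while $\tau_p(x,y)\geq 1-\epsilon$ for every $p>p_*$.
\end{enumerate}
If $\Gamma$ is word-hyperbolic, then every sufficiently high power of any given Cayley graph of $\Gamma$ has these properties.
\end{theorem}

Question 11.37 of Lyons and Peres \cite{LP} asks whether the FMSF is connected on every graph that is roughly isometric to a tree. Theorem \ref{main1} shows that it is not: the high powers of the 4-regular tree are counterexamples. Since the FMSF of a tree is the tree itself, the number of trees in the FMSF of a free group depends on the generating set.

\begin{theorem}\label{main2}
Suppose in addition that $\Gamma$ is one-ended and finitely presented. Then the graph $G$ of Theorem \ref{main1} can be chosen so that the following also hold.
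\begin{enumerate}
\item $p_u=p_*$.
\item At $p_u$ there are infinitely many infinite clusters almost surely.
\end{enumerate}
Again, if $\Gamma$ is word-hyperbolic, then every sufficiently high power of a given Cayley graph will do.
\end{theorem}

Benjamini and Schramm \cite{BS96} asked when the infinite cluster is unique at $p_u$. They proved in \cite{BS01} that it is unique if the graph is transitive, nonamenable, planar and one-ended. This covers the standard Cayley graph of the fundamental group of a closed orientable surface of genus at least 2. By Theorem \ref{main2}, the high powers of the same graph have infinitely many infinite clusters at $p_u$. So uniqueness at $p_u$ is not a property of the group, and it is not invariant under rough isometries.

Both theorems follow from Lemma \ref{exist}, which provides the generating sets, together with Theorem \ref{jump} (the jump), Theorem \ref{trees} (the number of trees) and Theorem \ref{unique} (the identification of $p_u$).

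The closest earlier result on forests is due to Pete and Tim\'ar \cite{PT}. They found two Cayley graphs of one virtually free group such that the Free {\it Uniform} Spanning Forest is connected on one and disconnected on the other, and they pointed to the question for the FMSF. The FMSF is necessarily disconnected on groups that are not treeable, and it was recently shown to be disconnected on high-dimensional Euclidean lattices \cite{HD}. Neither fact applies to virtually free groups.

Non-uniqueness at $p_u$ was proved for the product of a regular tree with $\mathbb Z$ by Schonmann \cite{Sc}, for nonamenable products by Peres \cite{Pe}, and for Kazhdan groups by Lyons and Schramm \cite{LS}. Further classes of groups were added by Gaboriau and Tucker-Drob \cite{GT} and by Hutchcroft and Pan \cite{HPan}. These results rest on a product structure or on special subgroups. Hutchcroft and Pan also discuss a conjectural link with the vanishing of the first $\ell^2$-Betti number. Theorem \ref{main2} needs no structure of this kind, and it applies to groups whose first $\ell^2$-Betti number is positive. As far as we know, it was open whether the behavior at $p_u$ can depend on the generators. The inequality $p_c<p_u$ has been announced for all nonamenable quasitransitive graphs \cite{OA}. We do not use this, since on our graphs it has a short direct proof.

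\begin{definition}\label{msf} ({\bf Free Minimal Spanning Forest})
Given distinct labels $\lambda(e)$ on the edges of a connected locally finite graph, let $\F(\lambda)$ consist of the edges that do not have the largest label on any cycle. The FMSF is $\F(\lambda)$ for independent uniform $[0,1]$ labels. For distinct vertices $x,y$ put
$$Z(x,y):=\inf_{P}\ \max_{e\in P}\lambda(e),$$
where $P$ ranges over the paths from $x$ to $y$.
\end{definition}

The next lemma is related to the {\it weak insertion tolerance} of Tim\'ar \cite{T18}. By lowering its label, one can put a missing edge $\{x,y\}$ into the minimal forest, and the price is the loss of at most one other edge. The lost edge is the one whose label is $Z(x,y)$; see Section 2 of \cite{T18}, which builds on Lemma 3.15 of \cite{LPS}. In \cite{T18} this exchange is used to study the trees of a given forest. We ask whether there is more than one tree. In a spanning tree every insertion closes a cycle, so the price always has to be paid. We will construct graphs on which it is often not paid.

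\begin{lemma}\label{free} ({\bf Free insertion})
Let $e=\{x,y\}$ be an edge, and suppose that $Z(x,y)$ is not the label of any edge. Let $\lambda'$ be an injective labelling that equals $\lambda$ off $e$ and has $\lambda'(e)<Z(x,y)$. Then $e\notin\F(\lambda)$ and $\F(\lambda')=\F(\lambda)\cup\{e\}$. In particular, $x$ and $y$ lie in different trees of $\F(\lambda)$.
\end{lemma}

A fixed number is almost surely not a label. So it is enough to show that the distribution of $Z(x,y)$ has an atom, that is, that $\tau_p(x,y)$ jumps. To pass from disconnectedness to infinitely many trees we use the following known result.

\begin{theorem}\label{timar} (Tim\'ar \cite{T06}, \cite[Theorem 1.2]{T18})
On a Cayley graph with $p_c<p_u$, the FMSF has either one tree almost surely or infinitely many trees almost surely.
\end{theorem}

Theorem 1.2 of \cite{T18} is stated for graphs on which the free and wired minimal forests differ, which is equivalent to $p_c<p_u$ by \cite{LPS}. It also shows that the trees in Theorem \ref{main1} are indistinguishable and have infinitely many ends.

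We now fix notation. Let $\Gamma$ be nonamenable with identity $o$, let $S_0\not\ni o$ be a finite symmetric generating set, and put $d=|S_0|$ and $G_0=\Cay(\Gamma,S_0)$. {\it All distances and balls refer to $G_0$}, although percolation will take place on another Cayley graph $G$. We write $B(r)$ for the ball of radius $r$ around $o$, and $B(x,r)=xB(r)$. For a finitely supported function $f$ on $\Gamma$, let $\|f\|$ be the norm of convolution by $f$ on $\ell^2(\Gamma)$. This norm is monotone in $f$ among nonnegative functions. For a finite set $S$ put $\|S\|=\|{\bf 1}_S\|$. If $S$ is symmetric, this is the norm of the adjacency operator of $\Cay(\Gamma,S)$. Let $\mu$ be the uniform measure on $S_0$, and let $\rho=\|\mu\|$. By Kesten's theorem, $\rho<1$.

For an integer $k\geq 2$, let $j=j(k)$ be the least integer with
\begin{equation}\label{j}
\rho^{2j}\leq k^{-4}.
\end{equation}
Thus $j=O(\log k)$, and $|B(j+1)|\leq(d+1)^{j+1}$ is bounded by a power of $k$. The phrase ``$k$ is large'' will mean that $k$ exceeds a constant depending only on $\Gamma$ and $S_0$.

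\begin{definition}\label{spread} ({\bf Spread pair})
Let $A\subset B(k)\setminus\{o\}$ be nonempty, and let $S\subset\Gamma\setminus\{o\}$ be finite and symmetric. We call $(A,S)$ a {\it $k$-spread pair} if
$$B(j+1)A\subset S\cup\{o\}\qquad\text{and}\qquad |A|\geq\rho^{-k/2}\,\|S\|.$$
\end{definition}

The first condition implies $A\subset S$. It also implies that $S$ generates $\Gamma$, because $a=(as)s^{-1}$ for $a\in S_0$ and $s\in A$. Its meaning is that in $\Cay(\Gamma,S)$, every vertex near $w$ is adjacent to all other points of $wA$.

\begin{lemma}\label{exist}
For every large $k$ there is a $k$-spread pair. If $\Gamma$ is word-hyperbolic, then for every large $r$ there is a $k$-spread pair with $S=B(r)\setminus\{o\}$, where $k\to\infty$ as $r\to\infty$.
\end{lemma}

In Section \ref{s.pu} we use the Mass Transport Principle (MTP). On a Cayley graph it says that, under any invariant random rule for sending nonnegative mass between vertices, the expected amounts sent and received by $o$ are equal. See \cite{BLPS} or Chapter 8 of \cite{LP}.

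\section{Free insertions and spread generating sets}\label{s.tools}

In this section we prove the two lemmas of the introduction, and recall the consequence of nonamenability that drives the rest of the paper.

\begin{proof}[Proof of Lemma \ref{free}]
Put $z=Z(x,y)$. Since $z$ is not a label, every path from $x$ to $y$ contains an edge of label greater than $z$. In particular $\lambda(e)>z$. On the other hand, for every $q>z$ there is a path from $x$ to $y$ with all labels below $q$. Taking $q=\lambda(e)$ shows that $e\notin\F(\lambda)$. Every cycle through $e$ has another edge of label greater than $z>\lambda'(e)$, so $e\in\F(\lambda')$.

Let $f\neq e$. If $f$ is $\lambda$-maximal on a cycle, then it is $\lambda'$-maximal on the same cycle. Conversely, suppose that $f$ is $\lambda'$-maximal on a cycle $O$. If $e\notin O$, then $f$ is also $\lambda$-maximal on $O$. If $e\in O$, then $O\setminus\{e\}$ is a path from $x$ to $y$, so $\lambda(f)>z$. Choose a path $P$ from $x$ to $y$ with all $\lambda$-labels below $\lambda(f)$. The set $(O\setminus\{e,f\})\cup P$ connects the endpoints of $f$ by edges of smaller $\lambda$-label. Hence $f$ is $\lambda$-maximal on some cycle.

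We have shown that $\F(\lambda')=\F(\lambda)\cup\{e\}$. This set contains no cycle, so $x$ and $y$ are not connected in $\F(\lambda)$.
\end{proof}

Large powers of a generating set were first used in percolation by Pak and Smirnova-Nagnibeda \cite{PS}. The passage to a level set in the next proof, which avoids multiple edges, is an argument of Thom \cite{Th}.

\begin{proof}[Proof of Lemma \ref{exist}]
Let $\nu=\mu^{*k}$. This is a symmetric probability measure supported on $B(k)$, with $\|\nu\|\leq\rho^k$. In particular $\nu(o)\leq\rho^k\leq1/2$ for large $k$. The positive values of $\nu$ lie in $[d^{-k},1]$, so they fall into at most $N:=k\log_2d+1$ intervals of the form $(2^{-i-1},2^{-i}]$. Hence for some $i$ the symmetric set
$$A:=\{g\neq o\,:\,2^{-i-1}<\nu(g)\leq2^{-i}\}$$
has $\nu(A)\geq1/(2N)$. On $A$ we have $\nu(g)\geq\nu(A)/(2|A|)$. Therefore ${\bf 1}_A\leq4N|A|\,\nu$, and $\|A\|\leq4N\rho^k|A|$. Put
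$$S:=\big(B(j+1)A\cup AB(j+1)\big)\setminus\{o\}.$$
This set is symmetric, and
$$\|S\|\leq2|B(j+1)|\,\|A\|\leq 8N|B(j+1)|\,\rho^k|A|.$$
The factor $8N|B(j+1)|$ is bounded by a power of $k$, so $(A,S)$ is $k$-spread for large $k$.

Now let $\Gamma$ be word-hyperbolic. Then it has the rapid decay property (\cite{Ha} for free groups, \cite{dlH} in general): there is a constant $C$ such that $\|f\|\leq Cr^C\|f\|_2$ for every $r\geq1$ and every $f$ supported on $B(r)$. Given $r$, let $k$ be the largest integer with $k+j(k)+1\leq r$. Then $r-k=O(\log k)$. Put $A=B(k)\setminus\{o\}$ and $S=B(r)\setminus\{o\}$. The first condition of Definition \ref{spread} is clear. Since $|B(r)|\leq(d+1)^{r-k}|B(k)|$, rapid decay gives $\|S\|\leq k^{C'}|A|^{1/2}$ for some constant $C'$. Finally,
$$1=\|\nu\|_1\leq|B(k)|^{1/2}\|\nu\|_2\leq|B(k)|^{1/2}\rho^k,$$
so $|A|\geq\rho^{-2k}-1$. The second condition follows for large $k$.
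\end{proof}

The next lemma is a standard consequence of the spectral gap of Bernoulli shifts; compare \cite{LN}. What matters for us is that the bound depends only on $G_0$. It does not depend on the graph carrying the percolation, on $p$, or on the range of the rule that defines the set.

\begin{lemma}\label{gap}
Consider percolation with $p\in(0,1)$ on any Cayley graph $G$ of $\Gamma$. Let $R\subset\Gamma$ be a measurable $\Gamma$-equivariant function of the configuration, and suppose that $q:=\P(o\in R)>0$. Then
$$\P\big(R\cap B(j)=\emptyset\big)\leq\rho^{2j}\,\frac{1-q}{q}.$$
\end{lemma}

\begin{proof}
Let $\pi$ be the representation of $\Gamma$ on the square-integrable functions of the configuration $\omega$ that have mean zero. This space has an orthonormal basis consisting of the products
$$\prod_{e\in H}\frac{\omega(e)-p}{\sqrt{p(1-p)}},$$
where $H$ is a nonempty finite set of edges. The group permutes this basis with finite stabilizers. So $\pi$ is a direct sum of representations $\ell^2(\Gamma/\Lambda)$ with $\Lambda$ finite, and each of these embeds in $\ell^2(\Gamma)$. It follows that $\|\pi(\mu)\|\leq\rho$.

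Apply $\pi(\mu)^j$ to ${\bf 1}_{\{o\in R\}}-q$. We obtain that the random variable $\mu^{*j}(R)$, which has mean $q$, has variance at most $\rho^{2j}q(1-q)$. This variable is $0$ when $R$ misses $B(j)$, so Chebyshev's inequality gives the claim.
\end{proof}

\section{A jump of the connection probability, number of trees}\label{s.jump}

From now on $k$ is large, $(A,S)$ is a $k$-spread pair, and $G=\Cay(\Gamma,S)$. We consider percolation on $G$, and denote the cluster of $x$ by $C_x$. Put
$$p_0:=\frac1{k\|S\|},\qquad t(p):=\frac1{|A|}\sum_{s\in A}\tau_p(o,s).$$
By Definition \ref{spread},
\begin{equation}\label{degree}
p_0|S|\geq p_0|A|\geq\rho^{-k/2}/k.
\end{equation}

We will show that for $p\geq p_0$ the function $t$ omits almost all of the interval $[0,1]$. Forbidden intervals of this kind are familiar from bootstrap arguments, where they are combined with continuity to obtain a bound. Here the function starts below the interval and ends above it, so it cannot be continuous.

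Let us outline the reason for the forbidden interval. If $t(p)$ is not too small, then a noticeable proportion of the vertices $w$ have a cluster that fills a noticeable part of $wA$. By Lemma \ref{gap}, nearly every vertex $x$ has such a $w$ close to it. Then $x$ has a huge number of $G$-neighbors in $C_w$, so it is very likely to belong to $C_w$. The same holds for the $G_0$-neighbors of $x$. Hence connections along the edges of $G_0$ are nearly certain, and $t(p)$ is close to 1.

We begin with two estimates that go back to \cite{BS96}.

\begin{lemma}\label{start}
\hfill

(i) $t(p_0)<2/k$.

(ii) If $p\geq p_0/2$, then $\P(|C_o|=\infty)\geq3/4$.
\end{lemma}

\begin{proof}
The number of walks of length $n$ between two given vertices of $G$ is at most $\|S\|^n$. Hence for $s\neq o$ we have $\tau_{p_0}(o,s)\leq\sum_{n\geq1}k^{-n}<2/k$. This proves (i).

For (ii), note that $\|S\|\leq|S|/2$. So the number of edges of $G$ that leave a finite set $K$ is at least $(|S|-\|S\|)|K|\geq|S||K|/2$. Explore $C_o$ by testing, one at a time, the untested edges that lead from the part already found to its complement. The outcomes form an initial segment of an i.i.d.\ Bernoulli($p$) sequence. If $|C_o|=n$, then at least $|S|n/2$ tests are made, and only $n-1$ of them succeed. When $p|S|\geq4$, the Chernoff bound shows that this has probability at most $\exp(-p|S|n/16)$. By \eqref{degree}, the sum over $n\geq1$ is at most $1/4$ for large $k$.
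\end{proof}

\begin{definition}\label{rich} ({\bf Rich and exceptional vertices})
A vertex $w$ is {\it rich} if $|C_w\cap wA|\geq|A|/k$, and {\it poor} otherwise. Put
\begin{align*}
U&:=\{x\,:\,\text{every vertex of $B(x,j)$ is poor}\},\\
T&:=\{x\,:\,\text{there is a rich $w\in B(x,j+1)$ with $x\notin C_w$}\}.
\end{align*}
The vertices of $X:=U\cup T$ are called {\it exceptional}.
\end{definition}

A vertex of $T$ touches a cluster other than its own at very many places. As in Section 3 of \cite{T18}, we want to rule out extensive touching between different components, although here a more elementary argument is available. In this section we only need the case of one vertex. The joint bound is for Section \ref{s.pu}.

\begin{lemma}\label{touch}
If $p\geq p_0$, then $\P(Y\subset T)\leq\exp(-k^2|Y|)$ for every finite $Y\subset\Gamma$.
\end{lemma}

\begin{proof}
Suppose that $Y\subset T$. For each $x\in Y$ choose a rich $w(x)\in B(x,j+1)$ with $x\notin C_{w(x)}$. Color the clusters red or blue, independently and uniformly. The expected number of $x\in Y$ such that $C_x$ is blue and $C_{w(x)}$ is red equals $|Y|/4$. Hence there is a set $I\subset Y$ with $|I|\geq|Y|/4$ such that
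\begin{equation}\label{cut}
\text{$w(x)$ is rich for every $x\in I$,}\quad\text{and}\quad K:=\bigcup_{x\in I}C_{w(x)}\ \text{ is disjoint from $I$.}
\end{equation}

Now fix a set $I$ and vertices $w(x)\in B(x,j+1)\setminus I$ for $x\in I$. We bound the probability of \eqref{cut}. Delete the vertices of $I$ from $G$, and let $K'$ be the union of the clusters of the $w(x)$ in the remaining graph. Then $K'$ is independent of the edges incident to $I$. If \eqref{cut} holds, then $K'=K$, and all edges between $I$ and $K'$ are closed. Moreover,
$$w(x)A\subset xB(j+1)A\subset xS\cup\{x\},$$
so every $x\in I$ has at least $|A|/k$ $G$-neighbors in $K'$. Conditioning on $K'$, we see that \eqref{cut} has probability at most $\exp(-p|I||A|/k)$.

Put $\beta:=|B(j+1)|\exp(-\rho^{-k/2}/k^2)$, which is less than 1 for large $k$. Summing over the choices of $I$ and of the $w(x)$, and using \eqref{degree}, we get
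$$\P(Y\subset T)\leq\sum_{I\subset Y,\ |I|\geq|Y|/4}\beta^{|I|}\leq(2\beta^{1/4})^{|Y|}.$$
For large $k$ we have $2\beta^{1/4}\leq\exp(-k^2)$.
\end{proof}

\begin{lemma}\label{regular}
\hfill

(i) If a path of $G_0$ avoids $X$, then all its vertices are in the same cluster.

(ii) If $p_0\leq p<1$ and $t(p)\geq2/k$, then $\P(o\in X)\leq2k^{-3}$.
\end{lemma}

\begin{proof}
Let $x,y\notin X$ be adjacent in $G_0$. Since $x\notin U$, there is a rich $w\in B(x,j)$. This $w$ is within distance $j+1$ of both $x$ and $y$. Neither of them is in $T$, so both are in $C_w$. This proves (i).

For (ii), observe that
$$t(p)=\E\,\frac{|C_o\cap A|}{|A|}\leq\P(o\text{ is rich})+\frac1k.$$
So $o$ is rich with probability at least $1/k$. Lemma \ref{gap}, applied to the set of rich vertices, and \eqref{j} give $\P(o\in U)\leq k\rho^{2j}\leq k^{-3}$. By Lemma \ref{touch}, $\P(o\in T)\leq\exp(-k^2)\leq k^{-3}$.
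\end{proof}

\begin{theorem}\label{jump}
There is a $p_*\in[p_0,1)$ with the following properties.
\begin{enumerate}
\item $t(p_*)\leq2/k$.
\item If $p_*<p<1$, then $\P(o\in X)\leq2k^{-3}$, and $\tau_p(o,s)\geq1-1/k$ for every $s\in A$.
\item At $p_*$ there are infinitely many infinite clusters almost surely, and $p_c<p_*\leq p_u$.
\end{enumerate}
\end{theorem}

\begin{proof}
The function $p\mapsto\tau_p(o,s)$ is nondecreasing. It is also lower semicontinuous, being the supremum of the connection probabilities within finite subgraphs, which are polynomials. So $\{p:t(p)\leq2/k\}$ is a closed interval $[0,p_*]$. It contains $p_0$ by Lemma \ref{start}, and it does not contain $1$. This gives Part 1.

Let $p_*<p<1$. Then $t(p)>2/k$, and Lemma \ref{regular} (ii) bounds $\P(o\in X)$. Every $s\in A$ is joined to $o$ by a path of $G_0$ with at most $k+1$ vertices. By Lemma \ref{regular} (i) and invariance,
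$$1-\tau_p(o,s)\leq2(k+1)k^{-3}\leq1/k.$$
This proves Part 2.

By Lemma \ref{start} (ii), $p_c\leq p_0/2<p_*$. If the infinite cluster were unique at $p_*$, then Harris' inequality would give $t(p_*)\geq(3/4)^2$, contradicting Part 1. The number of infinite clusters is almost surely constant and equal to $0$, $1$ or $\infty$ (see Chapter 7 of \cite{LP}), so it is $\infty$ at $p_*$. Uniqueness at one parameter implies uniqueness at all larger ones \cite{HP}, hence $p_*\leq p_u$.
\end{proof}

\begin{theorem}\label{trees}
The FMSF of $G$ has infinitely many trees almost surely. Moreover,
$$\frac1{|A|}\sum_{s\in A}\P(\text{$o$ and $s$ are in different trees})\geq1-\frac3k.$$
\end{theorem}

\begin{proof}
The edges of label at most $p$ form a percolation with parameter $p$. Therefore $\P(Z(o,s)<p_*)\leq\tau_{p_*}(o,s)$, and $\P(Z(o,s)\leq p)\geq\tau_p(o,s)$ for every $p$. Letting $p$ decrease to $p_*$ and using Theorem \ref{jump}, we obtain
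$$\frac1{|A|}\sum_{s\in A}\P\big(Z(o,s)=p_*\big)\geq\Big(1-\frac1k\Big)-\frac2k.$$
Almost surely no edge has label $p_*$. Since $A\subset S$, the pair $\{o,s\}$ is an edge of $G$. So on the event $Z(o,s)=p_*$, Lemma \ref{free} applies, and $o$ and $s$ are in different trees. This proves the displayed bound. In particular the FMSF is disconnected with positive probability. As $p_c<p_u$, Theorem \ref{timar} shows that it has infinitely many trees almost surely.
\end{proof}

To deduce Theorem \ref{main1}, take a $k$-spread pair from Lemma \ref{exist}, with $k$ large and $2/k\leq\epsilon$. Part 1 is Theorem \ref{trees}. For Part 2 take $x=o$, and let $y$ be an element of $A$ that minimizes $\tau_{p_*}(o,\cdot)$.

\section{Non-uniqueness at $p_u$}\label{s.pu}

In this section $\Gamma$ is also one-ended and finitely presented. We keep the notation of Section \ref{s.jump}, and put $L=2k$. A set of vertices is {\it $L$-connected} if it induces a connected subgraph of the $L$'th power of $G_0$. The {\it $L$-components} of a set are its maximal $L$-connected subsets. Since $\Gamma$ is finitely presented, there is an $\ell$ such that every closed walk of $G_0$ is a mod 2 sum of closed walks of length at most $\ell$. We take $k$ so large that $L\geq\ell$ and $L\geq k+j$.

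\begin{theorem}\label{unique}
For every $p>p_*$ there is a unique infinite cluster almost surely. Hence $p_u=p_*$.
\end{theorem}

Together with Part 3 of Theorem \ref{jump}, this proves Theorem \ref{main2}.

We know that exceptional vertices are rare when $p>p_*$. This is not enough, because an invariant set of small density can still separate infinite parts of the graph. A Peierls argument cannot be applied to $X$ directly either, since richness may depend on edges that are very far away when $p$ is close to $p_*$. Instead we show that an infinite $L$-component of $X$ would have to consist mostly of vertices of $T$. For the set $T$, Lemma \ref{touch} does provide a Peierls bound.

\begin{lemma}\label{finite}
If $p_*<p<1$, then almost surely every $L$-component of $X$ is finite.
\end{lemma}

\begin{proof}
Let $X_\infty$ be the union of the infinite $L$-components of $X$, and put $\xi=\P(o\in X_\infty)$. By Theorem \ref{jump}, $\xi\leq2k^{-3}$. We have to show that $\xi=0$.

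For each $s\in A$ fix a geodesic $\gamma_s$ of $G_0$ from $o$ to $s$. Define
$$W:=\{w\,:\,\text{the path $w\gamma_s$ meets $X_\infty$ for at least half of the $s\in A$}\}.$$
Each $\gamma_s$ has at most $k+1$ vertices. So by Markov's inequality,
$$\P(o\in W)\leq2(k+1)\xi\leq1/2.$$

Suppose that $x\in U\cap X_\infty$, and let $w\in B(x,j)$. Then $w$ is poor, so $ws\notin C_w$ for at least half of the $s\in A$. For each such $s$, the path $w\gamma_s$ meets $X$, by Lemma \ref{regular} (i). It does so within distance $k+j\leq L$ of $x$, hence in a vertex of $X_\infty$. Thus $B(x,j)\subset W$. Applying Lemma \ref{gap} to $R=\Gamma\setminus W$, we get
$$\P(o\in U\cap X_\infty)\leq\P\big(B(j)\subset W\big)\leq2k^{-4}\,\P(o\in W)\leq4(k+1)k^{-4}\xi\leq\xi/4.$$
Therefore
\begin{equation}\label{mostly}
\P(o\in T\cap X_\infty)\geq3\xi/4.
\end{equation}

Fix $m\geq1$. We partition $X_\infty$ invariantly into finite $L$-connected cells of at least $m$ vertices each. In this paragraph only, distances are measured in the subgraph that $X_\infty$ induces in the $L$'th power of $G_0$. Give the vertices independent uniform marks. Select {\it centers} greedily: a vertex is a center if no center of smaller mark is within distance $2m$ of it. The degrees are bounded, so almost surely there is no infinite sequence of vertices with decreasing marks and steps of length at most $2m$. Hence the rule is well defined. Assign each vertex to its nearest center, breaking ties in favor of the smallest mark. The resulting cells are $L$-connected and have radius at most $2m$. Each of them contains the ball of radius $m$ around its center, which has at least $m$ vertices because its $L$-component is infinite.

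When $o\in X_\infty$, let $\Pi$ be its cell. Let every vertex of $T\cap X_\infty$ spread unit mass evenly over its cell. By the MTP and \eqref{mostly},
$$\E\Big[{\bf 1}_{\{o\in X_\infty\}}\frac{|\Pi\cap T|}{|\Pi|}\Big]\geq\frac{3\xi}4.$$
It follows that the event $\{o\in X_\infty,\ |\Pi\cap T|\geq|\Pi|/2\}$ has probability at least $\xi/2$.

The number of $L$-connected sets of size $n$ that contain $o$ is at most $|B(L)|^{2n}\leq(d+1)^{4kn}$, as one sees by walking around a spanning tree. Each such set has at most $2^n$ subsets. Thus Lemma \ref{touch} gives
$$\frac\xi2\leq\sum_{n\geq m}\Big(2(d+1)^{4k}\exp(-k^2/2)\Big)^n.$$
For large $k$ the expression in parentheses is less than 1. Letting $m\to\infty$, we conclude that $\xi=0$.
\end{proof}

The next lemma is a form of the connectivity of cutsets, due to Babson and Benjamini \cite{BB}. The parity proof is that of Tim\'ar \cite{T07}.

\begin{lemma}\label{cutset}
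If every $L$-component of a set $Y\subset\Gamma$ is finite, then $G_0\setminus Y$ has at most one infinite component.
\end{lemma}

\begin{proof}
Suppose that $x$ and $y$ lie in different infinite components of $G_0\setminus Y$, and let $K$ be the component of $x$. Denote the $L$-components of $Y$ by $Y_1,Y_2,\ldots$, and let $E_i$ be the set of edges of $G_0$ between $K$ and $Y_i$. The sets $E_i$ partition the edge boundary of $K$.

Every closed walk crosses this boundary an even number of times. A closed walk of length at most $\ell\leq L$ can meet only one of the $Y_i$. So such a walk crosses each $E_i$ an even number of times. By the choice of $\ell$, the same is then true of every closed walk.

A path from $x$ to $y$ crosses the boundary of $K$ an odd number of times, so it crosses some $E_i$ an odd number of times. By the previous paragraph, every path from $x$ to $y$ crosses this same $E_i$ an odd number of times. Hence the finite set $Y_i$ separates $x$ from $y$, and both lie in infinite components of $G_0\setminus Y_i$. This is impossible, because $G_0$ has one end.
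\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
We may assume that $p<1$. By Lemmas \ref{finite} and \ref{cutset}, almost surely $G_0\setminus X$ has at most one infinite component. By Lemma \ref{regular} (i), this component is contained in a single cluster.

If $K$ is a finite component of $G_0\setminus X$, then at least $(1-\rho)d|K|$ edges of $G_0$ lead from $K$ to $X$. For each of these edges, let its endpoint in $X$ spread unit mass evenly over $K$. A vertex of $X$ sends out mass at most $d$, and a vertex of $K$ receives at least $(1-\rho)d$. So by the MTP, $o$ lies in a finite component of $G_0\setminus X$ with probability at most $\P(o\in X)/(1-\rho)$. Using Part 2 of Theorem \ref{jump}, the probability that $o$ is not in an infinite component of $G_0\setminus X$ is at most
$$2k^{-3}\Big(1+\frac1{1-\rho}\Big)\leq\frac14.$$
Consequently $\tau_p(x,y)\geq1/2$ for all $x,y\in\Gamma$.

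Lyons and Schramm \cite[Theorem 4.1]{LS} proved that if percolation on a Cayley graph has more than one infinite cluster, then $\inf_{x,y}\tau_p(x,y)=0$. Since infinite clusters exist at $p$, there is exactly one. Thus $p_u\leq p_*$, and the reverse inequality is in Theorem \ref{jump}.
\end{proof}

\begin{exmp}
A small spectral radius is not sufficient for Theorem \ref{main1}. The standard Cayley graph of a free group of large rank has arbitrarily small spectral radius. Yet its FMSF is connected, and $\tau_p(x,y)=p$ for adjacent $x,y$. What this graph lacks is the overlap between the neighborhoods of nearby vertices that is required in Definition \ref{spread}.
\end{exmp}

\begin{remark}
Nonamenability is necessary in Part 2 of Theorem \ref{main1}. On an amenable Cayley graph there is at most one infinite cluster for every $p$ (see Chapter 7 of \cite{LP}). So, up to a null set, $x$ and $y$ are connected exactly when they are connected in every large ball with wired boundary. This makes $\tau_p(x,y)$ an infimum of polynomials as well as a supremum of polynomials, and hence continuous. Thus a finitely generated group is amenable if and only if the connection probabilities are continuous in $p$ on all of its Cayley graphs.
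\end{remark}

\begin{remark}
Finite presentability and one-endedness enter only through Lemma \ref{cutset}. We do not know whether Theorem \ref{main2} holds for every nonamenable group with $p_u<1$. Our results also say nothing about a prescribed Cayley graph of small degree, such as the square of the standard Cayley graph of a surface group.
\end{remark}

\end{document}
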